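\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\hp}{\hat p}
\newcommand{\seq}{\subseteq}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\del}{del}
\DeclareMathOperator{\miss}{miss}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[A polynomial window for Ramsey properties]{A polynomial scaling window for Ramsey properties of random graphs}
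\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a graph $H$ and $r\ge2$, we investigate how abruptly the random graph $G_{n,p}$ acquires the property that every $r$-coloring of its edges contains a monochromatic copy of $H$. For cliques, cycles and, more generally, all strictly $2$-balanced collapsible graphs with a cycle, the threshold $\hp$ is known to be sharp, but the proofs provide no polynomial rate. We prove that for these graphs the transition takes place in a window $(1\pm n^{-c})\hp$, where $c=c(H,r)>0$. We also show that at $p=(1+\eps)\hp$ the property fails with probability only $\exp(-\eps^{O(1)}n^2p)$, and that it survives the deletion of any $\eps^{O(1)}n^2p$ edges. These statements are new already for triangles and two colors.

In our proof we present an alternative to Friedgut's criterion. We show directly that a coloring with few monochromatic copies can be traded for a coloring with none, at the price of a small decrease in the density.
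\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ramsey properties of random graphs}
Write $F\to(H)_r$ if each coloring of the edges of $F$ with $r$ colors produces a monochromatic copy of $H$. For a graph $H$ with at least three vertices let
\[
 m_2(H):=\max\Big\{\frac{e_F-1}{v_F-2}\colon F\seq H,\ v_F\ge3\Big\},
\]
where $v_F$ and $e_F$ count vertices and edges. If only $F=H$ attains the maximum, then $H$ is \emph{strictly $2$-balanced}. The starting point of the subject is the following theorem on the binomial random graph $G_{n,p}$.

\begin{theorem}[R\"odl and Ruci\'nski \cite{RR93,RR95}]\label{thm:RR}
For every $r\ge2$ and every graph $H$ containing a cycle there are $c,C>0$ such that
\[
 \lim_{n\to\infty}\PP\big(G_{n,p}\to(H)_r\big)=
 \begin{cases}0&\text{if }p\le cn^{-1/m_2(H)},\\ 1&\text{if }p\ge Cn^{-1/m_2(H)}.\end{cases}
\]
\end{theorem}

The proof of the $1$-statement yields more than is stated. When $C$ is large, every coloring has $\Omega(n^2p)$ monochromatic copies, and the probability of failure is $\exp(-\Omega(n^2p))$. This robust form is what makes the induction in \cite{RR95} work, and what gives applications to locally sparse Ramsey graphs. Kohayakawa, Schacht and Sp\"ohel \cite{KSS} proved a $1$-statement of the same robust kind for different graphs in the two colors, as a step towards a conjecture of Kohayakawa and Kreuter \cite{KK}. That conjecture is now a theorem \cite{MNS,BHH,KSW,CMSW}, so the order of magnitude of the threshold is understood. What happens between the two constants is much less clear.

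\subsection{Sharp thresholds}
Define $\hp=\hp(n)$ by $\PP(G_{n,\hp}\to(H)_r)=1/2$. Friedgut and Krivelevich \cite{FK} studied the sharpness of this threshold for trees. Friedgut, R\"odl, Ruci\'nski and Tetali \cite{FRRT} proved sharpness for $H=K_3$ and $r=2$, and Schacht and Schulenburg \cite{SS} did so for strictly $2$-balanced nearly bipartite graphs and $r=2$.

The closest earlier result to ours is due to Friedgut, Kuperwasser, Samotij and Schacht \cite{FKSS}. They call $H$ \emph{collapsible} if, for each edge $e$ and each end $x$ of $e$, there are an edge $f$ and a homomorphism from $H-f$ to $H-e$ that sends both ends of $f$ to $x$. As they show, this class contains all cliques and all graphs that become bipartite when some edge is removed. In particular it contains all cycles.

\begin{theorem}[\cite{FKSS}]\label{thm:FKSS}
Let $r\ge2$ and let $H$ be a strictly $2$-balanced collapsible graph containing a cycle. For every fixed $\eps>0$, the probability of $G_{n,p}\to(H)_r$ tends to $0$ if $p\le(1-\eps)\hp$ and to $1$ if $p\ge(1+\eps)\hp$.
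\end{theorem}

These results rest on Friedgut's criterion \cite{Fri} and are proved by contradiction. They leave two questions open. First, how small may $\eps$ be as a function of $n$? Second, is the property robust as soon as it holds? Theorem~\ref{thm:FKSS} does not exclude a whole interval of densities $[\hp,(1+\eps)\hp]$ in which $G_{n,p}$ is Ramsey but has a coloring with only $o(n^2p)$ monochromatic copies.

For random $k$-SAT, a polynomial scaling window was obtained only recently, by Carenini \cite{Car}. For the passage from few violated clauses to none in that model, see \cite{OAI,Pan}. In $k$-SAT the constraints are independent and their variables are chosen uniformly at random. The copies of $H$ in $G_{n,p}$ have neither feature, and our argument is different.

\subsection{Our results}
We answer both questions for all graphs covered by Theorem~\ref{thm:FKSS}.

\begin{theorem}[Main result]\label{thm:main}
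Let $r\ge2$ and let $H$ be a strictly $2$-balanced collapsible graph containing a cycle. There is a constant $C$ such that the following holds for all large $n$ and all $\eps$ with $n^{-1/C}\le\eps\le1/2$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $p\le(1-\eps)\hp$, then $\PP(G_{n,p}\to(H)_r)\le n^{-1/C}$.
\item If $p\ge(1+\eps)\hp$, then with probability at least $1-\exp(-\eps^Cn^2\hp)$ every graph $G'$ obtained from $G_{n,p}$ by deleting at most $\eps^Cn^2\hp$ edges satisfies $G'\to(H)_r$.
\end{enumerate}
\end{theorem}

In case (ii), every $r$-coloring has more than $\eps^Cn^2\hp$ monochromatic copies of $H$. Thus the robust form of Theorem~\ref{thm:RR} holds all the way down to the sharp threshold.

The theorem is best possible up to the value of $C$. Indeed, for $\eps=o((n^2\hp)^{-1/2})$ the random graphs with densities $(1\pm\eps)\hp$ are at total variation distance $o(1)$, so the relative width of the window is $n^{-\Theta(1)}$. Also, $G_{n,p}$ is empty with probability $\exp(-\Theta(n^2p))$.

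The exponential bound allows us to condition on very unlikely events. This gives a sharp threshold for random Folkman graphs, that is, for $H=K_t$ and $F=K_{t+1}$ below. Statements of this kind with a large constant in place of $1+\eps$ appear in \cite{RR95,KSS}.

\begin{corollary}\label{cor:folkman}
Let $H$ and $r$ be as in Theorem~\ref{thm:main}, and let $F$ be a graph with $m_2(F)>m_2(H)$. There is $c>0$ such that
\[
 \lim_{n\to\infty}\PP\big(G_{n,p}\to(H)_r\bigm| G_{n,p}\text{ is $F$-free}\big)=
 \begin{cases}0&\text{if }p=(1-\eps)\hp,\\ 1&\text{if }p=(1+\eps)\hp,\end{cases}
\]
whenever $n^{-c}\le\eps\le1/2$.
\end{corollary}

We do not prove that $\hp\,n^{1/m_2(H)}$ converges; see Section~\ref{sec:concl}.

\subsection{An alternative to Friedgut's criterion}
Let $\tau(G)$ be the least number of edges whose deletion leaves a graph $G'$ with $G'\not\to(H)_r$. This parameter is concentrated. Hence it suffices to show that if $\tau$ is small at some density, then it is zero at a slightly lower one.

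Suppose that $\tau(G\cup\Gamma)$ is small, where $\Gamma$ is a sparse independent random graph. Letting $\Gamma$ vary, we obtain a probability measure on almost proper colorings of $G$. This measure is spread out, because a rigid part of the coloring would be destroyed by $\Gamma$. Here we use the stars and constellations of \cite{FKSS}, and this is the only place where collapsibility enters.

We measure the spread by a packing linear program, and show that an uncolored edge can almost always be colored at a small cost in its value. To do so we remove a tree-like neighborhood of the edge and color it afresh. The removed pieces are located at random, so for each of them the coloring of the rest is unlikely to be in the way. Many pieces have to fail before the edge itself fails, which turns a small probability into a large power of it. Iterating, we reach $\tau=0$.

Several ingredients adapt known ideas. Lemma~\ref{lem:ext} is in the spirit of Spencer \cite{Spe}. Lemma~\ref{lem:count} combines the transference strategy of Conlon and Gowers \cite{CG} with the boosting argument of Trevisan, Tulsiani and Vadhan \cite{TTV}. Lemma~\ref{lem:pin} is a variant of the pinning lemma \cite{Mon,RT}, and Lemma~\ref{lem:dec} is related to decompositions of Austin \cite{Aus} and Eldan \cite{Eld}. Our linear program is reminiscent of spread measures \cite{FKNP}, and the selection of disjoint copies in Lemma~\ref{lem:force} follows an idea of Kreuter used in \cite{KSS}.

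\subsection{Organization of this paper}
Section~\ref{sec:prelim} contains the auxiliary results. Theorem~\ref{thm:main} and Corollary~\ref{cor:folkman} are proved in Section~\ref{sec:proof}, and Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Fix $H$ and $r$ as in Theorem~\ref{thm:main}, and put
\[
 v:=v_H,\qquad k:=e_H,\qquad m:=m_2(H)=\frac{k-1}{v-2}>1,\qquad q:=2\hp,\qquad N:=qn^2 .
\]
Theorem~\ref{thm:RR} gives $q=\Theta(n^{-1/m})$, so $n^{v-2}q^{k-1}=\Theta(1)$. A \emph{pair} is an edge of $K_n$, and a \emph{copy} is a copy of $H$ in $K_n$. Graphs on $[n]$ are identified with their edge sets. All constants depend only on $H$ and $r$, and $n$ is always large.

\subsection{Basic facts}
For a graph $F$ let
\[
 x(F):=v_F-2-\frac{e_F-1}{m}.
\]
Then $x(K_2)=x(H)=0$. Since $H$ is strictly $2$-balanced, it has minimum degree at least $2$, and there is $\gamma\in(0,1/m]$ such that
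\begin{equation}\label{eq:gamma}
 x(F)\ge\gamma\quad\text{for every other subgraph $F\seq H$ with at least one edge.}
\end{equation}
A copy $C$ is \emph{attached freely} to a graph $B$ at an edge $f$ if $B$ and $C$ have only $f$ and its two ends in common.

\begin{fact}\label{fact:free}
If $C$ is attached freely to $B$, then every copy in $B\cup C$ lies in $B$ or equals $C$.
\end{fact}

\begin{proof}
Let $C'$ be a copy in $B\cup C$ with $u\ge1$ vertices outside $B$. The edges of $C'$ at these vertices form, together with $f$, a subgraph of $C$ on $u+2$ vertices. So there are at most $mu$ of them. The other $v-u$ vertices of $C'$ thus span at least $1+m(v-u-2)$ edges. By \eqref{eq:gamma} we get $v-u=2$. Then $C'$ contains $C-f$, and its last edge is $f$.
\end{proof}

We use the deterministic lemma behind the $0$-statement of Theorem~\ref{thm:RR}.

\begin{theorem}[\cite{RR93}, see also \cite{NS}]\label{thm:sparse}
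If $m_2(H)>1$ and every subgraph $F$ of $B$ satisfies $e_F\le m_2(H)v_F$, then $B\not\to(H)_2$.
\end{theorem}

Let $X$ be a function of $G_{n,p}$, where $p\le q$, that changes by at most $1$ when one pair is changed. Freedman's inequality \cite{Fre}, applied to the edge exposure martingale, gives
\begin{equation}\label{eq:conc}
 \PP(|X-\EE X|\ge y)\le2\exp\big(-y^2/(N+y)\big)\qquad(y\ge0).
\end{equation}

\subsection{Extension counts}
A \emph{chain} of length $L$ from $f_0$ to $f_L$ is a sequence $f_0,C_1,f_1,\dots,C_L,f_L$ in which $f_{t-1}$ and $f_t$ are distinct edges of the copy $C_t$, and $C_{t+1}$ is attached freely to $C_1\cup\dots\cup C_t$ at $f_t$. It is \emph{straight} if $f_t\cap f_{t+2}=\emptyset$ for all $t$. It \emph{lies in} $G$ if all its edges other than $f_0,\dots,f_L$ belong to $G$. Let $d(f)$ be the number of copies $C\ni f$ with $C-f\seq G$, and put
\[
 h:=\lceil10/\gamma\rceil .
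\]

\begin{lemma}\label{lem:ext}
There is a constant $A$ such that, with probability $1-n^{-\Omega(1)}$, the graph $G=G_{n,q}$ has the following properties for all pairs $f\ne f'$.
\begin{enumerate}[label=\upshape(\alph*)]
\item\label{e:one} At most $A/q$ chains of length $1$ that start at $f$ lie in $G$.
\item\label{e:oneplus} At most $n^{-\gamma/2}/q$ of them contain $f'$ as an edge other than $f_1$.
\item\label{e:two} At most $n^{-\gamma/2}/q$ chains of length $2$ from $f$ to $f'$ lie in $G$.
\item\label{e:long} At most $An^{-2}q^{-h}$ straight chains of length $h$ from $f$ to $f'$ lie in $G$.
\item\label{e:mom} $\sum_g d(g)^{2kr}\le An^2$, where $g$ ranges over all pairs.
\item\label{e:overlap} For all but $n^{2-\gamma/2}$ pairs $g$, no two of the copies counted by $d(g)$ share a vertex outside $g$.
\item\label{e:dens} $e_G\le N$, and $e_F\le mv_F$ for all $F\seq G$ with $v_F\le(\log\log n)^2$.
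\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a fixed graph with a set $U_0$ of roots, placed in $[n]$. Let $X$ count the extensions to $F$ whose edges outside $F[U_0]$ lie in $G$. For $U_0\seq U\seq V(F)$ put $E_U:=n^{v_F-|U|}q^{e_F-e(F[U])}$. Adding $s$ extensions one at a time, and distinguishing which vertices of the next one have been used before, gives
\begin{equation}\label{eq:moments}
 \EE X^s\le\Big(E_{U_0}+(2sv_F)^{v_F}\max_{U\ne U_0}E_U\Big)^s .
\end{equation}
Take $s=\lceil10\log n\rceil$. With probability $1-n^{-10}$ we then have
\[
X=O\Big(E_{U_0}+(\log n)^{v_F}\max_{U\ne U_0}E_U\Big),
\]
and we may take a union bound over the positions of at most four roots.

Let $F$ be a chain of length $L$ without the edges $f_0,\dots,f_L$, and let $U\supseteq f_0$. Call the vertices of $C_t$ outside $f_{t-1}$ \emph{new} in $C_t$. Let $F_t\seq C_t$ be the graph on $(U\cap V(C_t))\cup f_{t-1}$ formed by $f_{t-1}$ and the edges of $F[U]$ in $C_t$. Then
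\[
 E_U=\Theta\big(q^{-L}n^{-y}\big),\qquad\text{where}\quad y:=|U|-2-\frac{e(F[U])}m=\sum_{t=1}^Lx(F_t).
\]
As $f_t\notin F_t$, we have $x(F_t)\ge\gamma$ if $U$ contains a vertex that is new in $C_t$, and $x(F_t)=0$ otherwise. This proves \ref{e:one} and \ref{e:oneplus}.

For \ref{e:two}, note that $f_2\seq U$ and $x(F_2)=x(F_2+f_2)+1/m$. If $F_2+f_2\ne C_2$, then $y\ge\gamma+1/m$. Otherwise both ends of $f_1$ lie in $U$, since they have degree at least $2$ in $C_2$. Then $x(F_1)\ge\gamma$, and again $y\ge\gamma+1/m$. So $E_U=O(n^{-\gamma}/q)$ in all cases.

For \ref{e:long}, we have $y=2$ if $U=f_0\cup f_h$, and we claim that $y\ge2+\gamma$ for larger $U$. Suppose that $U$ meets every $f_t$. By straightness, each vertex of $f_t$ with $t\ge2$ is new in $C_t$ or in $C_{t-1}$. Hence $y\ge\gamma(h-1)/2\ge2+\gamma$. If $U$ misses some $f_t$, then cut the chain there and read its second part backwards. This writes $y-2$ as a sum of nonnegative terms, one of which is at least $\gamma$.

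For \ref{e:mom}, apply \eqref{eq:moments} to $H$ minus an edge, rooted at the ends of that edge. All $E_U$ are $O(1)$. So $d(g)$ has bounded moments, and $\max_gd(g)\le w$ with probability $1-O(1/n)$, for some $w=(\log n)^{O(1)}$. The sum $\sum_g\min\{d(g),w\}^{2kr}$ has mean $O(n^2)$. Changing a pair $f$ affects at most as many terms as there are chains in \ref{e:one}, and this number has second moment $O(q^{-2})$. By the Efron--Stein inequality the variance of the sum is $O(Nq^{-2}w^{4kr})=O(n^3)$. Chebyshev's inequality gives \ref{e:mom}.

The expected number of exceptions in \ref{e:overlap} is $O(n^{2-\gamma})$, by \eqref{eq:gamma}. Finally, \ref{e:dens} follows from \eqref{eq:conc} and a first moment bound. There are $n^{o(1)}$ graphs $F$ of the given order, and $e_F>mv_F$ implies $e_F\ge mv_F+1/(v-2)$.
\end{proof}

\subsection{A counting lemma with polynomial error}
Let $B$ be a graph whose edges have colors in $[r]$, and let $W=(W_1,\dots,W_r)$ be nonnegative functions on pairs. Put
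\[
 t(B;W):=n^{-v_B}\sum_{\iota}\ \prod_{f\in B}W_{\text{color of }f}(\iota(f)),
\]
where $\iota$ runs over the injections from $V(B)$ to $[n]$. For a partial coloring $\chi$ of the pairs, define $t(B;\chi)$ by using the functions $X_j:=\mathbf 1[\chi=j]/q$.

\begin{lemma}\label{lem:count}
Let $\cB$ be a finite family of edge-colored graphs $B$ with $m_2(B)<m$. There is $c>0$ such that, with probability $1-n^{-\Omega(1)}$, for every partial coloring $\chi$ of $G=G_{n,q}$ there are $[0,1]$-valued $W_1,\dots,W_r$ with
\[
|t(B;\chi)-t(B;W)|\le n^{-c}\qquad\text{for all }B\in\cB.
\]
\end{lemma}

\begin{proof}
Let $b_0$ bound the number of edges of the graphs in $\cB$. Choose $c_0>0$ such that $x(F)\ge c_0$ for all their subgraphs $F$ with at least two edges. Put $\rho:=n^{-c_0/(4b_0)}$, $\theta:=\rho^{1/20}$ and $\nu:=\mathbf 1_G/q$. For functions on pairs let $\ip{g}{g'}:=n^{-2}\sum_{x\ne y}g(xy)g'(xy)$. We may assume that $e_G\le N$.

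Replacing the functions $X_j$ by $W_j$ one edge at a time, we write $t(B;\chi)-t(B;W)$ as a sum of at most $b_0$ terms $\ip{X_j-W_j}{\varphi}$. Here $\varphi(xy)$ is $n^{2-v_B}$ times a sum over the injections that send a given edge of $B$ to $xy$, averaged over the two orientations. Each summand is a product in which some of the other edges, the \emph{sparse} ones, carry a function $X_i$, and the rest carry a function $W_i$.

Let $\Phi\ge\varphi$ be obtained by replacing each $X_i$ by $\nu$ and each $W_i$ by $1$, and expand $\ip{\nu+1}{\Phi^2}$ as a sum over two injections. Its expectation is $O(1)$. The terms in which the two injections share the image of a sparse edge have total expectation $O(n^{-c_0})$. By Markov's inequality we may assume, for each of the finitely many $\Phi$, that the whole sum is at most $1/\theta$ and that these terms contribute at most $n^{-c_0/2}$.

Given $\chi$ and $W$, keep each colored edge independently with probability $\rho$. Let $\tilde\varphi$ be computed from the kept edges, with their weights divided by $\rho$. It is an unbiased estimate of $\varphi$, and
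\[
\EE\ip{\nu+1}{(\tilde\varphi-\varphi)^2}\le\rho^{-b_0}n^{-c_0/2}=n^{-c_0/4}.
\]
So some sample of at most $4\rho N$ edges satisfies $\ip{\nu+1}{|\tilde\varphi-\varphi|}\le\theta$. For $\psi:=\min\{\tilde\varphi,\theta^{-2}\}$ we get
\[
 \ip{\nu+1}{|\psi-\varphi|}\le\theta+\theta^2\ip{\nu+1}{\varphi^2}\le2\theta .
\]

Start with $W=0$. As long as $|t(B;\chi)-t(B;W)|>3b_0\theta$ for some $B$, the above yields a color $j$ and a function $g=\pm\psi$ with $\ip{X_j-W_j}{g}>\theta$. Replace $W_j$ by $W_j+\theta^5g$, truncated to $[0,1]$. It suffices to show that no color is updated $s:=\lceil4\theta^{-6}\rceil$ times.

Suppose that $j$ is the first color for which this happens. Let $g^1,\dots,g^s$ be its updates, and let $W^t$ be the value of $W_j$ just before the $t$-th one. Put $g^*:=\max\{0,\frac1s\sum_tg^t\}$ and $u:=\mathbf 1[g^*>0]$. Truncation does not increase the distance to $u$. Telescoping $\ip{u-W^t}{u-W^t}$ therefore gives
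\[
 \frac1s\sum_t\ip{u-W^t}{g^t}\le\frac1{2s\theta^5}+\frac{\theta^5\theta^{-4}}2\le\frac{5\theta}8 .
\]
Since $0\le X_j\le\nu$, we obtain
\[
 \theta<\frac1s\sum_t\ip{X_j-W^t}{g^t}\le\ip{\nu-1}{g^*}+\frac{5\theta}8 .
\]
The function $g^*$ takes values in $[0,\theta^{-2}]$. It is determined by at most $rs$ colored samples and as many choices from a bounded set. So it belongs to a family of size $\exp(O(\theta^{-6}\rho N\log n))$ that does not depend on $G$. By Chernoff's bound, a fixed member satisfies $\ip{\nu-1}{g^*}>3\theta/8$ with probability $\exp(-\Omega(\theta^6N))$. As $\rho=\theta^{20}$, a union bound completes the proof.
\end{proof}

\subsection{Forced pairs}
Fix a color $i$. For each color $j\ne i$ take a graph $H-e_j$, where $e_j$ is an edge of $H$, and color it with $j$. Gluing these graphs along the ends of the edges $e_j$ gives a \emph{star}, and the two common vertices are its \emph{base}. A \emph{constellation} arises from $H$ by replacing every edge by a star with that base, always with the same $i$. The original vertices form its base.

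Stars and constellations $B$ satisfy $m_2(B)<m$. Indeed, a subgraph $F$ with at least two base vertices has $e_F\le m(v_F-2)$, because $u$ non-base vertices of one piece $H-e_j$ meet at most $mu$ edges. In a subgraph with at most one base vertex, every block lies in a single piece, which is a proper subgraph of $H$.

\begin{definition}
A graph on $[n]$ is \emph{good} if it has the properties in Lemma~\ref{lem:ext} and the property in Lemma~\ref{lem:count}, with $\cB$ the family of all stars and constellations.
\end{definition}

Subgraphs of good graphs are good. Hence $G_{n,p}$ is good with probability $1-n^{-\Omega(1)}$ for every $p\le q$.

A partial coloring $\chi$ \emph{blocks} the color $j$ at a pair $f$ if some copy through $f$ has all its other edges colored $j$. It \emph{forces} $f$ if it blocks at least $r-1$ colors there. Let $\cX_\eta$ be the family of partial colorings whose domain is a good graph and which force at least $\eta n^2$ pairs.

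A \emph{state} of a graph $G$ is a map $\sigma$ from the pairs to $\{0,1,\dots,r\}$ that vanishes outside $G$ and is not constant and nonzero on any copy. Put
\[
 \del_G(\sigma):=|\{f\in G\colon\sigma_f=0\}|,\qquad
 \miss_\chi(\sigma):=|\{f\in\operatorname{dom}\chi\colon\sigma_f\ne\chi_f\}| .
\]
Thus $\tau(G)=\min_\sigma\del_G(\sigma)$.

\begin{lemma}\label{lem:force}
There are constants $C_1\ge1$ and $c_1>0$ with the following property. Let $n^{-c_1}\le\eta\le c_1$, let $\zeta:=\eta^{C_1}$, and fix $\chi\in\cX_\eta$. With probability at least $1-\ee^{-4\zeta N}$, the graph $\Gamma=G_{n,\eta q}$ is such that every state $\sigma$ of every graph $G\supseteq\Gamma$ satisfies
\[
\del_G(\sigma)+\miss_\chi(\sigma)\ge4\zeta N.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ext}\ref{e:overlap}, at least $\eta n^2/2$ pairs are the base of a star in $\chi$. So some star $B$, say without the color $i$, has $t(B;\chi)=\Omega(\eta)$. For $W$ as in Lemma~\ref{lem:count} we get $t(B;W)=\Omega(\eta)$.

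Let $x$ be a base vertex of $B$. By collapsibility, each piece $H-e_j$ of $B$ receives a homomorphism from some $H-f_j$ that sends both ends of $f_j$ to $x$. Let $B^*$ be a constellation built from the pieces $H-f_j$. It has a color-preserving homomorphism to $B$ that sends its whole base to $x$. So $B^*$ is a subgraph of a bounded blow-up of $B$. Applying Jensen's inequality once for each vertex of $B$ shows that the homomorphism density of this blow-up in $W$ is at least a constant power of that of $B$. Non-injective maps contribute $O(1/n)$. Hence $t(B^*;W)\ge\eta^{O(1)}$, and so $t(B^*;\chi)\ge\eta^{O(1)}$ if $c_1$ is small.

It follows that $\chi$ contains at least $\eta^{O(1)}n^v$ constellations $B^*$. The base of each spans a copy $C$ in the graph $F$ of pairs at which all colors other than $i$ are blocked. One copy $C$ supports $O(\prod_{f\in C}d(f)^{r-1})$ constellations, where $d$ refers to the domain of $\chi$. By Lemma~\ref{lem:ext}\ref{e:mom} and the inequality of the means, the squares of these numbers sum to $O(n^v)$. By Cauchy--Schwarz, $F$ contains at least $\eta^{O(1)}n^v$ copies.

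For each $f\in F$ fix $r-1$ copies that block the colors other than $i$ at $f$, and let $S(f)$ be the set of their edges other than $f$. Two copies in $F\cap\Gamma$ \emph{conflict} if they share an edge, or if they contain edges $f$ and $f'$, respectively, with $S(f)\cap S(f')\ne\emptyset$. Let $X$ be the largest size of a family of copies in $F\cap\Gamma$ with no conflict.

The expected number of copies in $F\cap\Gamma$ is at least $\eta^{O(1)}N$. The expected number of conflicts is $O(N)$. For copies sharing an edge this follows from \eqref{eq:gamma}. For edge-disjoint copies, each $f$ admits only $O(1/q)$ pairs $f'$, by Lemma~\ref{lem:ext}\ref{e:one}, and the expected number of copies in $\Gamma$ through a given pair is $O(q)$. Keep each copy with a suitable probability $\eta^{O(1)}$, and then drop one copy from each remaining conflict. This shows that $\EE X\ge\eta^{O(1)}N$.

Changing one pair of $\Gamma$ changes $X$ by at most $1$. By \eqref{eq:conc}, for large $C_1$ and small $c_1$ we have $X\ge4\zeta N$ with the required probability. Finally, every copy in $F\cap\Gamma$ has an edge $f$ such that $\sigma_f=0$ or $\sigma$ differs from $\chi$ somewhere on $S(f)$. Otherwise all its edges would have color $i$. Hence $\del_G(\sigma)+\miss_\chi(\sigma)\ge X$.
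\end{proof}

\subsection{Nearly independent pieces of a measure}
We write $\KL(\cdot\|\cdot)$ for relative entropy and $I$ for mutual information. For a set $P$ of pairs, $\sigma_P$ is the restriction of $\sigma$ to $P$.

\begin{lemma}\label{lem:pin}
Let $b$ be a constant and let $S$ be a set of at most $N$ pairs. Let $\pi$ be a finite measure on the sets $Y\seq S$ with $|Y|\le b$ such that
\[
 \pi(u\in Y)=O(1/N)\quad\text{and}\quad\pi(u,w\in Y)=O(n^{-\gamma/2}/N)\qquad\text{for all }u\ne w .
\]
Put $c_2:=\gamma/(10b)$. For every random map $\sigma\colon S\to\{0,\dots,r\}$ there is $P\seq S$ with $|P|\le n^{-c_2}N$ and
\[
 \int\sum_{u\in Y}I(\sigma_u;\sigma_{Y-u}\mid\sigma_P)\,d\pi(Y)\le n^{-c_2}.
\]
\end{lemma}

\begin{proof}
Let $\rho:=n^{-\gamma/(4b)}$ and $s:=\lceil\rho^{-1/2}\rceil$. Let $P'$ contain each element of $S$ independently with probability $\rho$. Let $P$ be the union of $t$ further independent sets of this kind, where $t$ is uniform in $\{0,\dots,s-1\}$. The conditional entropies of $\sigma_u$ telescope, so
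\[
\EE\,I(\sigma_u;\sigma_{P'}\mid\sigma_P)\le\frac{\log(r+1)}s\qquad\text{for every }u.
\]

Fix $u$ with $\pi_u:=\pi(u\in Y)>0$. Let $Y_u$ and $Y_u'$ be independent and distributed as $Y-u$ under $\pi(\cdot\mid u\in Y)$. The $\chi^2$-divergence of $P'\cup Y_u$ from $P'$ is
\[
 \EE\rho^{-|Y_u\cap Y_u'|}-1\le\rho^{-b}\,\PP(Y_u\cap Y_u'\ne\emptyset)=O\big(n^{-\gamma/4}/(N\pi_u)\big).
\]
The total variation distance is at most the square root of this. Therefore
\[
 \EE\,I(\sigma_u;\sigma_{Y_u}\mid\sigma_P)\le\EE\,I(\sigma_u;\sigma_{P'\cup Y_u}\mid\sigma_P)=O\big(1/s+n^{-\gamma/8}(N\pi_u)^{-1/2}\big).
\]
Multiply by $\pi_u$ and sum over $u$. The integral in the lemma thus has expectation $O(n^{-\gamma/(8b)})$, and so has $|P|/N$. Markov's inequality gives the required set.
\end{proof}

\begin{lemma}\label{lem:dec}
Let $\mu$ be a probability measure on a finite set $\Omega$, let $\phi$ map $\Omega$ to a Euclidean space with $\|\phi\|^2\le\beta$, and let $K>0$. There are finitely many probability measures $\mu_i\le2\ee^{4K\beta}\mu$ whose average is at most $2\mu$ and which satisfy
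\begin{equation}\label{eq:subg}
 \EE_{\mu_i}\exp\ip{z}{\phi-\EE_{\mu_i}\phi}\le\exp\big(\|z\|^2/(4K)\big)\qquad\text{for all }z.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde\mu$ be any probability measure on $\Omega$. Let $\mu'$ maximize $K\|\EE_{\mu'}\phi\|^2-\KL(\mu'\|\tilde\mu)$, and put $y:=\EE_{\mu'}\phi$. By convexity of the square, $\mu'$ also maximizes $2K\ip{y}{\EE_{\mu'}\phi}-\KL(\mu'\|\tilde\mu)$ for this fixed $y$. So $\mu'$ is proportional to $\ee^{2K\ip y\phi}\tilde\mu$, and $\mu'\le\ee^{4K\beta}\tilde\mu$.

For any $\mu''$, the first objective at $\mu''$ minus its value at $\mu'$ equals
\[
K\|\EE_{\mu''}\phi-y\|^2-\KL(\mu''\|\mu').
\]
This is at most $0$. The logarithm of the left side of \eqref{eq:subg} for $\mu'$ is the maximum over $\mu''$ of $\ip z{\EE_{\mu''}\phi-y}-\KL(\mu''\|\mu')$. Hence $\mu'$ satisfies \eqref{eq:subg}.

Now start with $\mu$. As long as the remaining mass is at least $1/2$, apply the above to the normalized remainder $\tilde\mu\le2\mu$ and subtract $\frac12\ee^{-4K\beta}\mu'$ from the remainder. The measures $\mu'$ obtained in this way are as required.
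\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The theorem follows by iterating the next statement.

\begin{lemma}[Main lemma]\label{lem:main}
There are constants $a\in(0,1)$, $a_0\in(0,1/10]$, $M\ge2/a_0$ and $\delta_0>0$ such that, for all $p\le q$ and $n^{-a_0}\le\delta\le\delta_0$,
\[
 \PP\big(\tau(G_{n,p})>\delta^MN\big)\le\PP\big(\tau(G_{n,p+\delta^aq})>\delta N\big)+\delta .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\delta_0^a\le1/6$. Given $\delta\in[n^{-a_0},\delta_0]$, put $\delta_1:=\delta$ and $\delta_{j+1}:=\max\{\delta_j^M,n^{-a_0}\}$, and stop at the first $J$ with $\delta_J=n^{-a_0}$. Then $\sum_j\delta_j^a\le3\delta^a$, $\sum_j\delta_j\le3\delta$ and $\delta_J^MN<1$. Apply Lemma~\ref{lem:main} with $\delta_J,\dots,\delta_1$ in turn. Since $q=2\hp$, we get for all $p\le\hp$ that
\begin{equation}\label{eq:iter}
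 \PP\big(G_{n,p}\to(H)_r\big)=\PP\big(\tau(G_{n,p})>0\big)\le\PP\big(\tau(G_{n,p+6\delta^a\hp})>\delta N\big)+3\delta .
\end{equation}
Note that $\tau$ is monotone and that \eqref{eq:conc} applies to it.

We have $\tau(G_{n,\hp})=0$ with probability $1/2$. So \eqref{eq:conc} gives $\EE\tau(G_{n,\hp})=O(\sqrt N)$, and then $\PP(\tau(G_{n,\hp})>n^{-a_0}N)\le n^{-a_0}$. Now \eqref{eq:iter} with $\delta=n^{-a_0}$ and $p=(1-6\delta^a)\hp$ gives (i).

For (ii), use \eqref{eq:iter} with $p=\hp$ and $\delta=\min\{\delta_0,(\eps/6)^{1/a}\}$. It shows that $\tau(G_{n,(1+\eps)\hp})>\delta N$ with probability at least $1/2-3\delta$, which we may assume to be at least $1/4$. By \eqref{eq:conc}, the mean of this variable is at least $\delta N-O(\sqrt N)$. Hence it exceeds $\delta N/2$ with probability $1-\exp(-\Omega(\delta^2N))$. This gives (ii) for large $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:folkman}]
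Being $F$-free is a decreasing property, so the first case follows from Theorem~\ref{thm:main}(i) and Harris's inequality \cite{Har}. Some $F'\seq F$ has $x(F')<0$. By Harris's inequality again, $G_{n,p}$ is $F'$-free with probability at least $\exp(-O(n^{x(F')}N))$. For small $c$ this is much larger than the probability of failure in Theorem~\ref{thm:main}(ii).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}
With $C_1$ from Lemma~\ref{lem:force}, put
\[
 a:=\frac1{2C_1},\qquad\eta:=\delta^a,\qquad\zeta:=\eta^{C_1}=\delta^{1/2},\qquad\Lambda:=\delta^{-1/2}.
\]
Two further constants $D$ and $b$, depending only on $H$ and $r$, are fixed in Section~\ref{sec:repair}. After that we choose $a_0$ small, put $M:=\lceil2/a_0\rceil$, and choose $\delta_0$ small.

For a finite measure $\nu$ on the set $\Omega$ of all maps from the pairs to $\{0,\dots,r\}$, let
\[
 \load(\nu):=\max\Big\{\ee^{-N}\nu(\Omega),\ \max_{\chi\in\cX_\eta}\sum_\sigma\nu(\sigma)\ee^{-\miss_\chi(\sigma)}\Big\}.
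\]
The first term only ensures that the next quantity is finite. For a graph $G$ define
\[
 Z(G):=\max\Big\{\sum_\sigma\nu(\sigma)\ee^{-\Lambda\del_G(\sigma)}\colon\nu\text{ is a measure on states of $G$},\ \load(\nu)\le1\Big\}.
\]
Fix a maximizer $\nu_G$ for each $G$. Let $\mu_G$ be the probability measure given by $\mu_G(\sigma):=\nu_G(\sigma)\ee^{-\Lambda\del_G(\sigma)}/Z(G)$. Then
\begin{equation}\label{eq:load}
 \load(\mu_G)\le1/Z(G).
\end{equation}
Setting a state to $0$ on some edges cannot decrease any $\miss_\chi$. Consequently
\begin{equation}\label{eq:mono}
 Z(G')\ge Z(G)\quad\text{for }G'\seq G.
\end{equation}
The states of $G$ that vanish on an edge $e$ are states of $G-e$, so
\begin{equation}\label{eq:edge}
 \mu_G(\sigma_e=0)\le\ee^{-\Lambda}Z(G-e)/Z(G).
\end{equation}

Let $G=G_{n,p}$. We shall prove two claims.

\begin{claim}\label{cl:cap}
$\PP\big(Z(G)<\ee^{\zeta N}\big)\le\PP\big(\tau(G_{n,p+\eta q})>\delta N\big)+\delta/4$.
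\end{claim}

\begin{claim}\label{cl:repair}
For every pair $e$,
\[
\PP\big(G\text{ is good},\ Z(G)\ge\ee^{\zeta N},\ Z(G-e)>\ee^{\Lambda/2}Z(G)\bigm|e\in G\big)\le\delta^{M+2}.
\]
\end{claim}

They imply the lemma as follows. We have $\tau(G)\le\sum_{e\in G}\mu_G(\sigma_e=0)$. By \eqref{eq:edge} and Claim~\ref{cl:repair},
\[
 \EE\big[\tau(G)\,\mathbf 1[G\text{ is good},\ Z(G)\ge\ee^{\zeta N}]\big]\le p\binom n2\big(\delta^{M+2}+\ee^{-\Lambda/2}\big)\le\delta^{M+2}N .
\]
By Markov's inequality, the probability that $G$ is good, $Z(G)\ge\ee^{\zeta N}$ and $\tau(G)>\delta^MN$ is at most $\delta^2$. For small $a_0$, the probability that $G$ is not good is at most $\delta/4$. Together with Claim~\ref{cl:cap} this proves Lemma~\ref{lem:main}.\qed

\subsection{Proof of Claim~\ref{cl:cap}}
Let $\Gamma=G_{n,\eta q}$ be independent of $G$, and let $\cE$ be the event that $\tau(G\cup\Gamma)\le\delta N$. The density of $G\cup\Gamma$ is at most $p+\eta q$. So the right side of the claim bounds the probability that $\PP(\cE\mid G)<\delta/4$.

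Fix $G$ with $\PP(\cE\mid G)\ge\delta/4$. Sample $\Gamma$ conditionally on $\cE$, take an optimal state of $G\cup\Gamma$, and set it to $0$ outside $G$. Let $\nu$ be the law of the resulting state of $G$. It is supported on states with $\del_G\le\delta N$. Since $\delta\le\zeta$, Lemma~\ref{lem:force} gives
\[
\nu(\miss_\chi<3\zeta N)\le(4/\delta)\,\ee^{-4\zeta N}\qquad\text{for each }\chi\in\cX_\eta.
\]
Thus $\load(\nu)\le\ee^{-2\zeta N}$. Scaling $\nu$ up, we get $Z(G)\ge\ee^{2\zeta N-\Lambda\delta N}=\ee^{\zeta N}$.\qed

\subsection{Proof of Claim~\ref{cl:repair}}\label{sec:repair}
Throughout, probabilities are conditional on $e\in G$. Let $\ell$ be the least integer with $L:=(k-1)^\ell\ge(M+4)\log(1/\delta)$, and put
\[
 K_0:=\lceil2/\gamma\rceil,\quad R:=K_0(\ell+h+2),\quad Q:=\eta^{-1/10},\quad M':=\lceil2(M+4)/a\rceil .
\]
Note that $R=O(\log\log(1/\delta))$.

Let $\lambda\ge1$ be a constant that bounds $n^{v-2}q^{k-1}$ times the number of copies through a given edge on a given set of $v$ vertices. So each free attachment at a given pair multiplies an expected count by at most $\lambda$. Choose $D$ so large that
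\begin{equation}\label{eq:D}
 \xi:=(h+1)\frac{\lambda^{h+D+1}}{(D+1)!}\quad\text{satisfies}\quad2\lambda\sqrt\xi\le1/\ee,
\end{equation}
and put $b:=kD^{h+1}$.

\subsubsection{The neighborhood of $e$}
Let $B_0:=\{e\}$, and let $B_{t+1}$ be the union of $B_t$ and all copies in $G$ that have an edge in $B_t$. The \emph{depth} of an edge is the first $t$ for which it lies in $B_t$. The \emph{level} of a copy is the least depth of its edges.

List the copies of levels $0,\dots,R-1$ in order of level, and add them to $B_0$ one by one. A copy is \emph{free} if it is attached freely when it is added, \emph{redundant} if it brings no new edge, and \emph{costly} otherwise. Adding a copy that meets the current graph in $F$ changes the value of $x(\cdot)$ by $-x(F)$. This is $0$ for free and redundant copies, and at most $-\gamma$ for costly ones.

\begin{fact}\label{fact:ball}
If $G$ is good, then there are fewer than $K_0$ costly copies, and $B_R\not\to(H)_2$.
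\end{fact}

\begin{proof}
Take the first $K_0$ costly copies, or all of them if there are fewer. Close this family under two rules. With a costly copy, include the copies that introduced its old vertices and edges. With a free copy, include the copy that introduced its old edge. The second rule lowers the level, so the closure has $O(R)$ members.

Let $B$ be the union of the closure and $e$. Each member meets $e$ and the earlier members in the same graph as it did in the full list. If there were $K_0$ costly members, then $x(B)\le-2$ and hence $e_B>mv_B$. This contradicts Lemma~\ref{lem:ext}\ref{e:dens}. So $B$ contains all costly copies, and $B\not\to(H)_2$ by Theorem~\ref{thm:sparse}.

A vertex introduced by a free copy outside the closure lies in no member of the closure. Hence $B_R$ arises from $B$ by successive free attachments. Give the new edges of each attached copy both colors. By Fact~\ref{fact:free}, no monochromatic copy appears.
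\end{proof}

For good $G$ we can therefore fix $t_0\ge1$ such that there is no costly copy at the levels $t_0-1,\dots,t_0+\ell+h$. By Fact~\ref{fact:free}, a redundant copy at such a level $t$ lies in $B_t$. If $t\ge t_0$, a second application shows that it lies in $B_{t-1}$ or has level $t-1$, which is impossible.

So an edge $f$ of depth $t$, where $t_0\le t\le t_0+\ell+h$, lies in exactly one copy of level $t-1$, its \emph{parent copy}. All other copies through $f$ are free and attached at $f$. We call them the \emph{child copies} of $f$, and we call $f$ the \emph{parent} of their other edges. The edges of depth $t_0+\ell$ are called \emph{roots}.

\subsubsection{Control trees}
Let $f$ be a pair with ordered ends $(x,y)$, and let $C\ni f$ be a copy. The \emph{successor} of $f$ in $C$ is the lexicographically first edge of $C$ that avoids $x$. Its ends are ordered with $y$ first if $y$ is one of them, and increasingly otherwise. Chains that follow successors are straight.

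A \emph{control tree} $T$ at a pair $g$ is built as follows. Generation $0$ consists of $g$, ordered increasingly. For $i=0,\dots,h$, attach at most $D$ copies at each pair of generation $i$, each of them freely to everything built so far. If $i<h$, the successors in these copies form generation $i+1$. We use the following terms.
\begin{itemize}
\item $I(T)$ is the set of pairs of generations $1,\dots,h$, and the pairs of generation $h$ are the \emph{leaves}.
\item $Y(T)$ is the set of edges of the copies attached at leaves, excluding the leaves. Thus $|Y(T)|\le b$.
\item $T$ is \emph{over} a graph $S_0$ if all its edges outside $I(T)\cup\{g\}$ lie in $S_0$, and the copies attached at each leaf $f$ are all the copies through $f$ in $S_0+f$.
\item A state \emph{opens} $T$ if, at each leaf, at least two colors are not blocked by the copies attached there.
\end{itemize}
Given $S_0$, let $\pi_g$ be the measure that gives each control tree $T$ at $g$ over $S_0$ the weight $(2q)^{|I(T)|}$. Put
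\[
\kappa_1:=\zeta/5,\qquad \kappa:=\kappa_1^b/4.
\]

\begin{fact}\label{fact:open}
Let $S$ be good and $S_0\seq S$. Then $\pi_g$ has total mass $O(1)$. If $\mu$ is a probability measure on states of $S$ with $\load(\mu)\le\ee^{-\zeta N/2}$, then
\[
 \pi_g\big\{T\colon\mu(\sigma\text{ opens }T)<\kappa\big\}=O(\eta).
\]
\end{fact}

\begin{proof}
By Lemma~\ref{lem:ext}\ref{e:one}, the choices for one copy and its successor have total weight at most $2A$. The copies at the leaves are determined. So the total mass is $O(1)$, and any prescribed part of a tree can be completed with weight $O(1)$. Parts \ref{e:long} and \ref{e:one} of that lemma now give
\begin{equation}\label{eq:leaf}
 \pi_g(f\text{ is a leaf})=O(n^{-2})\qquad\text{and}\qquad\pi_g(u\in Y(T))=O(1/N).
\end{equation}

Next, $\pi_g(u,w\in Y(T))=O(n^{-\gamma/2}/N)$ for $u\ne w$. There are three cases.
\begin{itemize}
\item If $u$ and $w$ lie in the same copy at a leaf, then \ref{e:oneplus} leaves $n^{-\gamma/2}/q$ choices for this leaf, and \eqref{eq:leaf} applies.
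\item If they lie in two copies at the same leaf, use \ref{e:two} in the same way.
\item If they belong to different leaves, first choose the branch leading to $u$, with weight $O(1/N)$. Then follow the branch of $w$ down to generation $h-1$, with weight $O(1)$. What remains is a chain of length $2$ ending at $w$, and these have weight at most $2n^{-\gamma/2}$ by \ref{e:two}.
\end{itemize}

So Lemma~\ref{lem:pin} applies and yields a set $P$. Let $\omega$ be the value of $\sigma_P$ for $\sigma\sim\mu$, and let $\mu^\omega$ be the conditional measure. Let $\tilde\mu^\omega$ be the product of the one-edge marginals of $\mu^\omega$. The relative entropy between these two measures on $Y=Y(T)$ is at most the sum over $u\in Y$ of the mutual informations of $\sigma_u$ and $\sigma_{Y-u}$ under $\mu^\omega$. By Pinsker's and Markov's inequalities, their total variation distance on $Y(T)$ is at most $\kappa_1^b/2$, except for a set of $(T,\omega)$ of measure $2n^{-c_2}\kappa_1^{-2b}$. This is at most $\eta$ when $a_0$ is small.

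Except with probability $(r+1)^{|P|}\ee^{-\zeta N/4}\le\eta$, the value $\omega$ has $\mu$-probability at least $\ee^{-\zeta N/4}$, and then $\load(\mu^\omega)\le\ee^{-\zeta N/4}$. For such $\omega$, define a partial coloring by $\chi_u:=j$ whenever $j\in[r]$ and $\mu^\omega(\sigma_u=j)>1-\kappa_1$. Its domain lies in $S$ and is therefore good. By Jensen's inequality,
\[
\EE_{\mu^\omega}\ee^{-\miss_\chi}\ge\ee^{-\kappa_1N}>\load(\mu^\omega).
\]
Hence $\chi\notin\cX_\eta$, that is, $\chi$ forces fewer than $\eta n^2$ pairs. By \eqref{eq:leaf}, the trees with a forced leaf have weight $O(\eta)$.

Suppose that $\chi$ forces no leaf of $T$. At a leaf $f$, choose two colors $j\ne j'$ that $\chi$ does not block. Each copy $C$ attached at $f$ has distinct edges $u,w\ne f$ such that $\chi$ colors neither $u$ with $j$ nor $w$ with $j'$. Indeed, $C-f$ has at least two edges, and if $u$ is the only one not colored $j$, then any other edge will serve as $w$. Under $\tilde\mu^\omega$, all the events $\sigma_u\ne j$ and $\sigma_w\ne j'$ hold together with probability at least $\kappa_1^b$. They imply that $\sigma$ opens $T$.

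Thus $\mu^\omega(\sigma\text{ opens }T)\ge2\kappa$ outside a set of $(T,\omega)$ of measure $O(\eta)$. If $\mu(\sigma\text{ opens }T)<\kappa$, then $(T,\omega)$ lies in this set with probability at least $1/2$ over $\omega$. The fact follows.
\end{proof}

\subsubsection{Controllable edges}
Starting at a root $g$, attach all child copies, pass to their successors, and continue in this way up to the child copies of generation $h$. The root $g$ is \emph{nice} if we never meet more than $D$ child copies at one edge. In that case we obtain a control tree $T_g$.

Let $J$ be a set of nice roots, which we think of as \emph{released}. A root is \emph{controllable} if it is nice and not in $J$. An edge of depth $t$ with $t_0\le t<t_0+\ell$ is \emph{controllable} if each of its child copies contains a controllable edge of depth $t+1$.

\begin{fact}\label{fact:control}
Except with probability $2\delta^{M+3}$, either $G$ is not good or both of the following hold: $|B_R|\le Q$, and for every $J$ with $|J|<M'$ all edges of depth $t_0$ are controllable.
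\end{fact}

\begin{proof}
Every edge of depth at most $R$ is reached from $e$ by a sequence of at most $R$ copies of lower level, each sharing an edge with the one before. The expected number of such sequences with a marked final edge is $R^{O(R)}$. Indeed, each copy can overlap the earlier ones in $R^{O(1)}$ ways, and each way contributes $O(1)$ by \eqref{eq:gamma}. Note that $R^{O(R)}\le1/\delta$ for small $\delta_0$.

Let $s:=\lceil\log(1/\delta)\rceil$. The probability that $s$ free copies are attached at one edge of depth less than $R$ is at most $\delta^{-1}\lambda^s/s!\le\delta^{M+3}$. If this does not happen, then Fact~\ref{fact:ball} gives
\[
|B_R|\le\big(k(s+K_0)\big)^R=\exp\big(O((\log\log(1/\delta))^2)\big)\le Q.
\]

Suppose that some edge of depth $t_0$ is not controllable. Then it has a child copy none of whose other $k-1$ edges is controllable, and so on. After $\ell$ steps we have at most $L$ free copies and exactly $L$ uncontrollable roots. As $M'\le L/2$, at least half of these roots are not nice. Each of those starts a chain of at most $h$ free copies that follows successors and ends at an edge with $D+1$ free copies. By \eqref{eq:D}, the expected number of such configurations is at most
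\[
\delta^{-1}\lambda^L2^L\xi^{L/2}\le\delta^{-1}\ee^{-L}\le\delta^{M+3}.\qedhere
\]
\end{proof}

From now on assume that $G$ is good, that $Z(G)\ge\ee^{\zeta N}$, and that both conclusions of Fact~\ref{fact:control} hold. Let $|J|<M'$. Call all edges of depth $t_0$ \emph{active}. Call an edge of depth $t_0+1,\dots,t_0+\ell$ \emph{active} if it is controllable and its parent is active. Define
\[
 S_J:=G\setminus\Big(B_{t_0}\cup\{\text{active edges}\}\cup\bigcup_{g\text{ active root}}I(T_g)\Big).
\]
As $J$ grows, the set of active edges shrinks, so $S_\emptyset\seq S_J\seq G-e$. For an active root $g$, the tree $T_g$ is over $S_\emptyset$. From here on the measures $\pi_g$ refer to $S_0=S_\emptyset$.

\begin{fact}\label{fact:extend}
Let $\alpha$ be the $\mu_{S_J}$-probability that $\sigma$ opens $T_g$ for all active roots $g$. Then $Z(G)\ge\alpha\,\ee^{-Q}Z(G-e)$.
\end{fact}

\begin{proof}
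Take a state $\sigma$ of $S_J$ that opens all these trees. Color $B_{t_0}$ without a monochromatic copy, using Fact~\ref{fact:ball}. Color the other edges of $G\setminus S_J$ in order of depth, each differently from its parent. At a leaf choose, in addition, a color that is not blocked by its child copies. This is possible because two such colors exist.

A copy that meets $G\setminus S_J$ either lies in $B_{t_0}$ or is a child copy of an edge $f\in G\setminus S_J$. If $f$ is a leaf, the copy is not monochromatic by the choice of the color of $f$. Otherwise it contains an active edge or a successor, and that edge has a different color from $f$. So we obtain a state $\sigma'$ of $G$ with $\del_G(\sigma')=\del_{S_J}(\sigma)$.

At most $Q$ values have changed, so each $\miss_\chi$ has decreased by at most $Q$. Restrict $\nu_{S_J}$ to the states considered, push it forward, and multiply it by $\ee^{-Q}$. The result has load at most $1$. Hence $Z(G)\ge\alpha\ee^{-Q}Z(S_J)$, and \eqref{eq:mono} completes the proof.
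\end{proof}

\subsubsection{Guilty sets}
We need to know when the trees can be opened simultaneously. Write $\phi_T(\sigma)$ for the indicator that $\sigma$ opens $T$. Let $\phi(\sigma)$ be the vector of all these indicators in $\bigoplus_gL^2(\pi_g)$, where $g$ runs over the roots. Then $\|\phi\|^2=O(Q)$.

Apply Lemma~\ref{lem:dec} to $\mu_{S_J}$ and $\phi$ with $K=\sqrt N$. We fix the outcome as a function of $S_J$, $S_\emptyset$ and the set of roots. By \eqref{eq:load} and \eqref{eq:mono}, each of the resulting measures $\mu_i$ satisfies
\[
\load(\mu_i)\le2\ee^{O(Q\sqrt N)}\ee^{-\zeta N}\le\ee^{-\zeta N/2}.
\]
Put $y_i(T):=\EE_{\mu_i}\phi_T$.

Let $U$ be a nonempty set of roots, with a control tree $T_g$ over $S_\emptyset$ for each $g\in U$. The index $i$ \emph{accuses} $(T_g)_{g\in U}$ if either $U=\{g\}$ and $y_i(T_g)<\kappa$, or $|U|\ge2$ and
\begin{equation}\label{eq:corr}
 \Big|\EE_{\mu_i}\prod_{g\in U}\big(\phi_{T_g}-y_i(T_g)\big)\Big|>\Big(\frac\kappa{4Q}\Big)^{|U|}.
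\end{equation}
The tuple is \emph{guilty for $J$} if it is accused by more than a $(4Q)^{-|U|}$ fraction of the indices. When the trees are the actual trees in $G$, we also call $U$ guilty.

\begin{fact}\label{fact:guilty}
For each $U$, the tuples that are guilty for $J$ have $\prod_{g\in U}\pi_g$-measure at most $(O(Q\eta))^{|U|}$. If no set of active roots is guilty for $J$, then $\alpha\ge\kappa^Q/6$ in Fact~\ref{fact:extend}.
\end{fact}

\begin{proof}
Fix $i$, and let $j:=|U|\le Q$. For $j=1$ the accused trees have measure $O(\eta)$, by Fact~\ref{fact:open}.

Let $j\ge2$. The integral of the square of the left side of \eqref{eq:corr} equals $\EE\prod_{g\in U}X_g$, where
\[
X_g:=\ip{\phi(\sigma)-y_i}{\phi(\sigma')-y_i}_{L^2(\pi_g)}
\]
and $\sigma,\sigma'$ are independent samples from $\mu_i$. Given $\sigma'$, the variable $X_g$ is sub-Gaussian with variance proxy $O(1/K)$, by \eqref{eq:subg}. So $\EE|X_g|^j\le(O(j/K))^{j/2}$. By H\"older's and Markov's inequalities, the accused tuples have measure at most
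\[
 \big(O(Q^{5/2}\kappa^{-2}N^{-1/4})\big)^j\le\eta^j,
\]
provided that $a_0$ is small. Averaging over $i$ and applying Markov's inequality proves the first assertion.

Now suppose that no set of active roots is guilty. The fraction of indices that accuse some such set is at most $\sum_{j\ge1}Q^j(4Q)^{-j}\le1/3$. For any other index $i$, write $\phi_{T_g}=y_i(T_g)+(\phi_{T_g}-y_i(T_g))$ and expand the product over the active roots. The terms with one centered factor vanish, so
\[
 \EE_{\mu_i}\prod_g\phi_{T_g}\ge\Big(1-\sum_{j\ge2}Q^j(4Q)^{-j}\Big)\prod_gy_i(T_g)\ge\frac{\kappa^Q}2 .
\]
The average of the $\mu_i$ is at most $2\mu_{S_J}$. Hence $\alpha\ge\frac12\cdot\frac23\cdot\frac12\kappa^Q$.
\end{proof}

\subsubsection{Releasing the guilty sets}
Start with $J=\emptyset$. As long as $|J|<M'$ and some set of active roots is guilty for $J$, add such a set to $J$. If this process stops with $|J|<M'$, then Facts~\ref{fact:extend} and~\ref{fact:guilty} give
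\[
 \log\frac{Z(G-e)}{Z(G)}\le Q+Q\log\frac1\kappa+\log6\le\frac\Lambda2 .
\]
So it remains to bound the probability that the process adds disjoint sets $U_1,\dots,U_s$ whose union $U$ has size at least $M'$.

Suppose that this happens, and let $G'$ be obtained from $G$ by deleting $I(T_g)$ for all $g\in U$. The deletion does not change $B_0,\dots,B_{t_0+\ell}$. It leaves the roots in $U$ with no child copies, so they are still nice. It does not affect whether any other root is nice, nor the tree of such a root. Thus $G'$ and $t_0$ determine the roots, the active edges for every $J$, and the graph $S_\emptyset$. In particular they determine the measures $\pi_g$.

Let $J_i:=U_1\cup\dots\cup U_{i-1}$. The roots in $U_i\cup\dots\cup U_s$ are active for $J_i$, so their sets $I(T_g)$ are absent from $S_{J_i}$. Hence $S_{J_i}$ is determined by $G'$, $t_0$, the set $J_i$ and the trees $T_g$ with $g\in J_i$.

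The graph $G$ is recovered from $G'$ and the trees $T_g$ with $g\in U$. Since $p/(1-p)\le2q$, the probability of the outcome $G$ is at most the probability of the outcome $G'$ times $\prod_{g\in U}(2q)^{|I(T_g)|}$. We now fix $G'$, $t_0$ and $U_1,\dots,U_s$, and sum these weights over all possible trees. Here we keep only the conditions that, for each $i$, the graph $S_{J_i}$ is good, $Z(S_{J_i})\ge\ee^{\zeta N}$, and the tuple of trees at $U_i$ is guilty for $J_i$.

Sum first over the trees at $U_s$, then over those at $U_{s-1}$, and so on. At each stage the relevant graph $S_{J_i}$ is fixed, so Fact~\ref{fact:guilty} applies. The sum is therefore at most $(O(Q\eta))^{|U|}$.

There are at most $R$ choices for $t_0$, and at most $(2Q)^j$ choices for the sequence $U_1,\dots,U_s$ with $|U|=j$. Summing over $G'$, we find that the probability in question is at most
\[
 R\sum_{j\ge M'}\big(O(Q^2\eta)\big)^j\le R\,\eta^{M'/2}\le\delta^{M+3}.
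\]
Together with Fact~\ref{fact:control}, the total probability of failure is at most $3\delta^{M+3}\le\delta^{M+2}$. This proves Claim~\ref{cl:repair}, and with it Theorem~\ref{thm:main}.\qed

\section{Concluding remarks}\label{sec:concl}

We made no attempt to optimize the constant $C$ in Theorem~\ref{thm:main}, and our value is large. It would be interesting to know whether the relative width of the window is $\Theta((n^2\hp)^{-1/2})$, which is the least that the fluctuations of the number of edges allow.

Collapsibility was used only in Lemma~\ref{lem:force}, to find many copies of $H$ among the forced pairs. The rest of the proof works for every strictly $2$-balanced graph with a cycle. We do not know whether Theorem~\ref{thm:main}(ii) holds for all such graphs, for instance for the Petersen graph. Another natural next step is the asymmetric setting of \cite{KK,KSS}. There one would expect the copies of the denser graph to take over the role that the edges play here.

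Finally, we have not shown that $\hp\,n^{1/m_2(H)}$ converges. This question is raised in \cite{FKSS}, and Conlon \cite{Con} singles out the case of triangles and two colors. Theorem~\ref{thm:main} reduces it to a question about a concentrated parameter. It shows that for $p=cn^{-1/m_2(H)}$ the ratio $\EE\tau(G_{n,p})/(n^2p)$ tends to zero below the threshold and is bounded away from zero above it. So the threshold constant converges provided that this ratio converges for every $c$. A solution therefore no longer has to distinguish between colorings with no monochromatic copy and colorings with $o(n^2p)$ of them.

\end{document}
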